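\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}

\title[Torsion growth of mapping tori]{Vanishing and non-vanishing of torsion growth for polynomially growing mapping tori}
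\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20J05; Secondary 20E08, 20E26, 20F28, 57M07}

\begin{document}

\begin{abstract}
We prove that torsion homology growth vanishes along all Farber sequences for the mapping torus of any polynomially growing automorphism of a right-angled Artin group, twisted or not, and of many relatively hyperbolic groups. Along cofinal chains it suffices that the fibre has polynomial filling functions. Some hypothesis on the fibre is needed: we construct a residually finite mapping torus of type $\mathrm F$, with linearly growing monodromy, whose torsion growth in degree two takes every value in an interval as the residual chain varies. This disproves L\"uck's $\ell^2$-torsion conjecture for groups and a conjecture of Hughes and L\"uck.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a residually finite group of type $\mathrm F$. A \emph{residual chain} in $\Gamma$ is a descending sequence $(\Gamma_k)$ of finite index normal subgroups with trivial intersection. It is \emph{cofinal} if every finite index subgroup contains some $\Gamma_k$. L\"uck showed that the normalised rational Betti numbers of the $\Gamma_k$ converge to the $\ell^2$-Betti numbers of $\Gamma$, whichever residual chain is used \cite{Lueck94}. Much less is known about the normalised torsion
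\[
\tau_j(\Gamma_k)=\frac{\log|H_j(\Gamma_k,\Z)_{\tors}|}{[\Gamma:\Gamma_k]}.
\]

Its limit was computed for right-angled Artin groups by Okun--Schreve \cite{OS}, following \cite{AOS21}. Abert--Bergeron--Fr\k{a}czyk--Gaboriau \cite{ABFG} introduced the \emph{cheap rebuilding property}, which gives
\begin{equation}\label{eq:vanish}
\lim_{k\to\infty}\frac{\dim_\KK H_j(\Gamma_k,\KK)}{[\Gamma:\Gamma_k]}=0
\quad\text{and}\quad
\lim_{k\to\infty}\tau_j(\Gamma_k)=0
\end{equation}
for all fields $\KK$ and all Farber sequences, in particular for residual chains.

Building on the free-by-cyclic case \cite{AHK}, Andrew--Guerch--Hughes--Kudlinska \cite[Theorem~A]{AGHK} proved \eqref{eq:vanish} for the mapping torus $G\rtimes_\phi\Z$ of a polynomially growing automorphism in three situations: $G$ is residually finite and hyperbolic relative to a finite (possibly empty) family of virtually polycyclic groups; $G$ is a right-angled Coxeter group; or $G$ is a right-angled Artin group and $\phi$ is untwisted. We investigate how far the hypotheses on $G$ and $\phi$ can be relaxed. Our first result contains theirs and removes the restriction to untwisted automorphisms.

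\begin{thmx}\label{thm:A}
Let $\Gamma=G\rtimes_\phi\Z$, where $G$ is either
\begin{itemize}
\item a graph product of finitely many finitely generated abelian groups; or
\item residually finite and hyperbolic relative to finitely many subgroups, each of which is virtually polycyclic, a right-angled Artin group or a right-angled Coxeter group.
\end{itemize}
If $\phi$ is polynomially growing, then \eqref{eq:vanish} holds for every Farber sequence, every $j\ge0$ and every field $\KK$.
\end{thmx}

The proof follows the strategy of \cite{AGHK}, with two additions: an amalgam splitting which is invariant under twists (Lemma~\ref{lem:amalgam}), and a combination theorem for arbitrary peripheral subgroups (Theorem~\ref{thm:comb}).

For cofinal chains no splittings are needed. Write $\chi\colon G\rtimes_\phi\Z\to\Z$ for the projection. The filling condition below is defined in Section~\ref{sec:fill}. It is empty for $j\le1$, and it holds for all $j$ if $G$ is $\mathrm{CAT}(0)$ or automatic.

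\begin{thmx}\label{thm:B}
Let $\Gamma=G\rtimes_\phi\Z$, with $G$ of type $\mathrm F_\infty$ and $\phi$ subexponentially growing.
\begin{enumerate}
\item If $G$ has polynomial fillings up to degree $j$, then \eqref{eq:vanish} holds in degree $j$ for every sequence of finite index subgroups with $[\Z:\chi(\Gamma_k)]\to\infty$, and so for every cofinal chain.
\item If $G$ is residually finite, of type $\mathrm F$, and has polynomial fillings in all degrees, then the $\ell^2$-torsion $\rho^{(2)}(\Gamma)$ is zero.
\end{enumerate}
\end{thmx}

These theorems suggest that polynomial growth alone might force the torsion growth to vanish. Our principal result is that this fails in every degree $j\ge2$. Put $\lambda=(3+\sqrt5)/2$.

\begin{thmx}\label{thm:C}
For every $j\ge2$ there is a residually finite group $G$ of type $\mathrm F$ with a linearly growing automorphism $\phi$ such that $\Gamma=G\rtimes_\phi\Z$ has the following properties.
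\begin{enumerate}
\item $\rho^{(2)}(\Gamma)=(-1)^j\log\lambda$.
\item For every sequence $(s_k)$ in $[0,\log\lambda]$ there is a cofinal residual chain $(\Gamma_k)$ with
\[
\tau_j(\Gamma_k)-s_k\to0\qquad\text{and}\qquad \tau_i(\Gamma_k)\to0\ \text{ for all } i\ne j.
\]
\end{enumerate}
\end{thmx}

So along cofinal chains, polynomial growth by itself implies vanishing exactly in the degrees $j\le1$. Moreover, the torsion growth of a group of type $\mathrm F$ can depend on the residual chain, and the limit need not exist.

\subsection{The \texorpdfstring{$\ell^2$}{l2}-torsion conjectures}

The following is the version for groups of \cite[Conjecture~1.11(3)]{Lueck13}; see \cite[Conjecture~1.1]{AGHK}.

\begin{conjecture}[L\"uck]\label{conj:L}
If $\Gamma$ is an infinite residually finite $\ell^2$-acyclic group of type $\mathrm{VF}$, then $\sum_j(-1)^j\tau_j(\Gamma_k)\to\rho^{(2)}(\Gamma)$ for every residual chain.
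\end{conjecture}

Hughes--L\"uck \cite{HL} verified it for the groups of \cite{AGHK} by proving that their $\ell^2$-torsion vanishes. They conjectured that the $\ell^2$-torsion of every subexponentially growing automorphism of a det-finite group vanishes. Residually finite groups of type $\mathrm F$ are det-finite, and for them the prediction is $\rho^{(2)}(G\rtimes_\phi\Z)=0$. Theorem~\ref{thm:B} confirms this when the fillings are polynomial. Together with Theorem~\ref{thm:A}, it proves Conjecture~\ref{conj:L} for all polynomially growing mapping tori of right-angled Artin groups. On the other hand, Theorem~\ref{thm:C} gives:

\begin{corx}
Conjecture~\ref{conj:L} and the conjecture of Hughes--L\"uck are both false.
\end{corx}

Some related statements were already known to fail. Kammeyer \cite{Kam} disproved the determinant approximation conjecture over the Heisenberg group, and with it $\ell^2$-torsion approximation for general finite complexes; the Heisenberg group itself satisfies Conjecture~\ref{conj:L}. Guo \cite{Guo} found exhausting towers of hyperbolic link complements without torsion, but these towers are not required to be normal. Avramidi--Okun--Schreve \cite{AOS24} disproved the prediction that the torsion growth of a closed aspherical manifold is concentrated in the middle degree.

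Our example is a graph-wreath product $A_L\rtimes\Z$ in the sense of Kropholler--Martino \cite{KM}, fibred by a character of Bestvina--Brady type \cite{BB}. The principle that the homology of a flag complex governs the homology growth of its right-angled Artin group comes from \cite{DL,AOS21,OS}, and the extreme value $\log\lambda$ could also be obtained from \cite{OS}. The new phenomenon is that the torsion is destroyed when, in the finite quotient, the stable letter has much larger order than the Artin generators.

We prove nothing about Conjecture~\ref{conj:L} for closed aspherical manifolds. We also leave open the following.

\begin{question}
Does Theorem~\ref{thm:B}(1) hold for every Farber sequence?
\end{question}

\section{Background}

\subsection{Growth of automorphisms}

Let $S$ be a finite generating set of $G$. We call $\phi\in\Aut(G)$ \emph{linearly}, \emph{polynomially} or \emph{subexponentially growing} if $\max_{s\in S}|\phi^n(s)|_S$ is $O(n)$, $O(n^d)$ for some $d$, or at most $e^{o(n)}$, respectively. Polynomial growth passes to positive powers, to induced automorphisms of quotients, and to restrictions to invariant undistorted subgroups. It also survives composition with conjugation by $g\in G$, because the $n$th power then changes by conjugation by $g\phi(g)\cdots\phi^{n-1}(g)$. We use these facts freely.

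\subsection{The cheap rebuilding property}

We call a group \emph{cheap} if it is residually finite and has the cheap $\alpha$-rebuilding property of \cite{ABFG} for every $\alpha$. Only the following properties are needed.

\begin{thm}[{\cite[Theorems~10.9 and~10.20, Corollary~10.13]{ABFG}}]\label{thm:cheap}
Let $\Gamma$ be a countable residually finite group.
\begin{enumerate}
\item If $\Gamma$ is cheap, then \eqref{eq:vanish} holds for all Farber sequences, degrees and fields.
\item A finite index subgroup of $\Gamma$ is cheap if and only if $\Gamma$ is.
\item If $\Gamma$ has an infinite virtually polycyclic normal subgroup with quotient of type $\mathrm F_\infty$, then $\Gamma$ is cheap.
\item If $\Gamma$ acts cocompactly on a contractible CW-complex, and the stabiliser of each cell is cheap and fixes the cell pointwise, then $\Gamma$ is cheap.
\end{enumerate}
\end{thm}

Mapping tori of finitely generated residually finite groups are residually finite. By (2), we may replace the monodromy by a positive power when proving that such a mapping torus is cheap.

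\begin{thm}[{\cite[Proposition~2.11, Theorem~3.1]{AGHK}}]\label{thm:free}
Let $G=G_1*\dots*G_k*F_N$, with the $G_i$ non-trivial, finitely generated and residually finite. Let $\phi\in\Aut(G)$ be polynomially growing and preserve the conjugacy class of each $G_i$.
\begin{enumerate}
\item If $k+N\ge2$, then a positive power of $\phi$ preserves the Bass--Serre tree of a non-trivial one-edge free splitting in which every $G_i$ is elliptic.
\item If the induced mapping tori of the $G_i$ are cheap, then so is $G\rtimes_\phi\Z$.
\end{enumerate}
\end{thm}

\subsection{Torsion}

The next estimate is a form of Gabber's inequality; compare \cite{ABFG}.

\begin{lemma}\label{lem:gabber}
Let $C$ be a chain complex of based free abelian groups of finite rank. Suppose that the boundary of each basis element of $C_{j+1}$ has $\ell^1$-norm at most $B$, where $B\ge1$. Then
\[\log|H_j(C)_\tors|\le\min(\rk C_j,\rk C_{j+1})\log B.\]
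\end{lemma}

\begin{proof}
The group $H_j(C)_\tors$ is the torsion subgroup of $\operatorname{coker}\partial_{j+1}$. Its order divides every minor of $\partial_{j+1}$ of size $\rk\partial_{j+1}$. Apply Hadamard's inequality to a non-zero such minor.
\end{proof}

Our convention for $\ell^2$-torsion is $\rho^{(2)}=\sum_i(-1)^{i+1}\log\det\partial_i$, where $\det$ is the Fuglede--Kadison determinant. Matrices over the integral group ring of a residually finite group have determinant at least $1$. Over such groups, $\rho^{(2)}$ is therefore a homotopy invariant of finite free $\ell^2$-acyclic complexes. It is additive over pushouts, invariant under induction, and multiplied by the index on restriction to a finite index subgroup. It vanishes for $\Z^r$ with $r\ge1$, and taking the product with a group of type $\mathrm F$ multiplies it by the Euler characteristic of that group. Mapping tori of groups of type $\mathrm F$ are $\ell^2$-acyclic. For all this see \cite[Theorem~1.39, Chapters~3 and~13]{Lueck02}.

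\section{Graph products of abelian groups}

A graph product of finitely many finitely generated abelian groups can be written as a graph product $G_L$, over a finite graph $L$, of cyclic groups of infinite or prime power order. It is residually finite and of type $\mathrm F_\infty$. We identify vertices with generators, and sets of vertices with full subgraphs. Put $\lk(S)=\bigcap_{u\in S}\lk(u)$, and write $u\le w$ if $\lk(u)\subseteq\st(w)$.

Let $\Aut^0(G_L)$ be the group generated by the automorphisms of the following kinds:
\begin{enumerate}
\item automorphisms of a single vertex group;
\item \emph{transvections} $u\mapsto uw^r$, where $u\le w$ and $u\ne w$;
\item \emph{partial conjugations}, which conjugate one component of $L\setminus\st(w)$ by $w$.
\end{enumerate}
By Corredor--Gutierrez \cite{CG}, who extended the Laurence--Servatius theorem, these and the labelled graph automorphisms generate $\Aut(G_L)$. Hence $\Aut^0(G_L)$ has finite index. For untwisted automorphisms of right-angled groups, the following lemma is due to Fioravanti \cite[Proposition~D]{Fio}.

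\begin{lemma}\label{lem:amalgam}
Suppose that $L$ is connected, has at least two vertices, and is not a join. Then $G_L=G_U*_{G_{U\cap U'}}G_{U'}$ for proper subsets $U,U'\subset L$ such that every element of $\Aut^0(G_L)$, after composition with an inner automorphism, preserves both $G_U$ and $G_{U'}$.
\end{lemma}

\begin{proof}
Call $B\subset L$ a \emph{cut} if $B$ is the link of a non-empty set and $L\setminus B$ is disconnected. The link of every vertex is a cut, as $L$ is not a join. Choose a minimal cut $B$ and put $S=\lk(B)$. Then $B$ and $S$ are non-empty and $B=\lk(S)$. Since $B\cup S$ is a join, some component $C$ of $L\setminus B$ is not contained in $S$. Define
\[
U=\bigcup_{c\in C}\st(c),\qquad U'=S\cup(L\setminus C).
\]
These are proper subsets, and every edge lies in one of them. This gives the amalgam.

The complement of $U'$ is $C\setminus S$. For $z\in C\setminus S$ we have $z\notin\lk(B)\cup\lk(S)$, so
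\begin{equation}\label{eq:notin}
B\not\subseteq\st(z)\quad\text{and}\quad S\not\subseteq\st(z).
\end{equation}
Thus $B_z=B\cap\lk(z)=\lk(S\cup\{z\})$ is a proper subset of $B$, and contains no cut. In particular $L\setminus B_z$ is connected. Also $C\ne\{z\}$, since otherwise $B_z=\lk(z)$.

Suppose that $u\le w$. If $u\in U$, then $u$ has a neighbour $c\in C$, and $w\in\st(c)\subseteq U$. Suppose instead that $u\in U'$ and $w\notin U'$. By \eqref{eq:notin} we have $u\notin B\cup S$, so $u$ lies in a component of $L\setminus B$ other than $C$. Then the cut $\lk(u)$ lies in $B_w$, a contradiction. Therefore the generators of kinds (1) and (2) preserve $G_U$ and $G_{U'}$.

A partial conjugation by $w$ preserves $G_X$ whenever $w\in X$, and so does conjugation by $w$. At most one $X\in\{U,U'\}$ omits $w$. It suffices to show that $X\setminus\st(w)$ is then connected, for the partial conjugation will restrict on $G_X$ to the identity or to conjugation by $w$.

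If $X=U$, then $\st(w)$ misses $C$ and the claim is clear. If $X=U'$, then $(B\cup S)\setminus\st(w)$ is a join by \eqref{eq:notin}. Every component of $L\setminus B$ other than $C$ misses $\st(w)$, and has a neighbour in $B\setminus B_w$ because $L\setminus B_w$ is connected. So $U'\setminus\st(w)$ is connected.
\end{proof}

\begin{thm}\label{thm:graph}
If $\phi\in\Aut(G_L)$ is polynomially growing, then $\Gamma=G_L\rtimes_\phi\Z$ is cheap.
\end{thm}

\begin{proof}
We induct on the number of vertices; if $L$ is empty then $\Gamma=\Z$. We may assume that $\phi\in\Aut^0(G_L)$. Let $L_0$ be the set of vertices adjacent to all others, so that $G_{L_0}$ is the centre of $G_L$.

\smallskip\noindent\textbf{Case 1:} \emph{$L_0$ is non-empty.}
The quotient $\Gamma/G_{L_0}=G_{L\setminus L_0}\rtimes\Z$ has type $\mathrm F_\infty$ and is cheap by induction. If $G_{L_0}$ is infinite, apply Theorem~\ref{thm:cheap}(3). If it is finite, then by residual finiteness a finite index subgroup of $\Gamma$ embeds with finite index in $\Gamma/G_{L_0}$, and Theorem~\ref{thm:cheap}(2) applies.

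\smallskip\noindent\textbf{Case 2:} \emph{$L_0$ is empty.}
Write $L$ as a join $L_1*L_2$, where $L_1$ has at least two vertices and is not a join, and $L_2$ may be empty. A relation $u\le w$ between vertices of different factors would put $w$ in $L_0$. Hence $\phi=\phi_1\times\phi_2$ with $\phi_i\in\Aut^0(G_{L_i})$.

We claim that a power of $\phi_1$ preserves a cocompact $G_{L_1}$-tree whose stabilisers are undistorted graph products on fewer vertices than $L_1$. If $L_1$ is connected, this is Lemma~\ref{lem:amalgam}. Otherwise the components of $L_1$ give the Grushko decomposition of $G_{L_1}$, and we apply Theorem~\ref{thm:free}(1) to a power of $\phi_1$. The vertex groups are then proper free factors. By uniqueness of the Grushko decomposition, each is isomorphic to the graph product on a union of some, but not all, components of $L_1$.

After passing to a power, $\Gamma$ acts on this tree without inversions, through its quotient $G_{L_1}\rtimes_{\phi_1}\Z$. Each stabiliser is a polynomially growing mapping torus of $H\times G_{L_2}$, where $H$ is the stabiliser in $G_{L_1}$. It is cheap by induction, and Theorem~\ref{thm:cheap}(4) finishes the proof.
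\end{proof}

\section{A combination theorem for relatively hyperbolic groups}

Let $G$ be torsion-free and non-elementary, and be hyperbolic and one-ended relative to finitely generated non-cyclic subgroups $P_1,\dots,P_r$. Guirardel--Levitt construct a cocompact $G$-tree $T$, the canonical JSJ tree, which is invariant under the automorphisms preserving the conjugacy classes of the $P_i$. It has the following properties \cite[Corollary~9.20]{GL17}, \cite[Section~3.3, Proposition~4.1]{GL15}.

Edge stabilisers are infinite. Each edge joins a non-elementary vertex to an \emph{elementary} one, whose stabiliser is a conjugate of some $P_i$ or a maximal loxodromic cyclic subgroup. Distinct edges at a non-elementary vertex $v$ have distinct stabilisers, and $v$ is of one of two types.
\begin{enumerate}
\item \emph{Surface type.} The group $G_v$ is the fundamental group of a compact hyperbolic surface, incident edge groups lie in boundary subgroups, and automorphisms fixing $v$ induce mapping classes.
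\item \emph{Rigid type.} The automorphisms fixing $v$ have finite image in $\Out(G_v)$. The group $G_v$ is hyperbolic relative to a finite family made up of one edge stabiliser for each $G_v$-orbit of edges at $v$, together with some conjugates of the $P_i$.
\end{enumerate}

For general $P_i$ the edge groups need not have type $\mathrm F_\infty$, so one cannot apply Theorem~\ref{thm:cheap}(4) to $T$ as in \cite{AGHK}. We avoid the edges at rigid vertices by using the relative Rips complex of Mart\'inez-Pedroza--Przytycki \cite{MP}. If $H$ is hyperbolic relative to $Q_1,\dots,Q_l$, this is a contractible cocompact simplicial $H$-complex with vertex set $H\sqcup\bigsqcup_iH/Q_i$. If $H$ is torsion-free, then simplices of positive dimension have trivial stabilisers, by malnormality.

\begin{thm}\label{thm:comb}
Let $G$ be residually finite, virtually torsion-free, and hyperbolic relative to infinite finitely generated subgroups $P_1,\dots,P_r$. Let $\phi\in\Aut(G)$ be polynomially growing and permute the conjugacy classes of the $P_i$, and put $\Gamma=G\rtimes_\phi\Z$. If each normaliser $N_\Gamma(P_i)\cong P_i\rtimes\Z$ is cheap, then $\Gamma$ is cheap.
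\end{thm}

\begin{proof}
Passing to a characteristic finite index subgroup of $G$, with its induced peripheral structure, or to a power of $\phi$, replaces the normalisers by finite index subgroups. So we may assume that $G$ is torsion-free and that $\phi$ preserves each peripheral conjugacy class. We may also discard the cyclic $P_i$.

A power of $\phi$ preserves the conjugacy class of each factor of the Grushko decomposition relative to the $P_i$, and these factors inherit the hypotheses. By Theorem~\ref{thm:free}(2) we may assume that $G$ is one-ended relative to the $P_i$. The elementary case is immediate. Otherwise $\Gamma$ acts on the tree $T$ above. After passing to a power, $\phi$ acts trivially on $G\backslash T$, and every rigid vertex has stabiliser of the form $\Gamma_v=G_v\times\langle z_v\rangle$.

Let $v$ be rigid, and let $\Gamma_v$ act on the relative Rips complex $X_v$ of $G_v$ through the projection to $G_v$. The element $z_v$ fixes every edge at $v$, as these edges are determined by their stabilisers in $G_v$. So the neighbours of $v$ are identified $\Gamma_v$-equivariantly with a set of vertices of $X_v$. Remove the open star of $v$ from $T$ and glue in $X_v$ along these vertices. Doing this equivariantly for every orbit of rigid vertices gives a cocompact $\Gamma$-complex $X$. It is a tree of contractible complexes, hence contractible.

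A cell stabiliser of $X$ fixes its cell pointwise and is one of the following: an infinite cyclic group $\langle z_v\rangle$; a group $\Z\rtimes\Z$; a finite index subgroup of a conjugate of some $N_\Gamma(P_i)$; or the stabiliser $\Gamma_v=G_v\rtimes_{\phi_v}\Z$ of a surface vertex. The first three are cheap.

In the last case we claim that a power of $\phi_v$ is a Dehn multi-twist. If not, the Nielsen--Thurston classification gives an essential two-sided simple closed curve $c$ such that the intersection number $i(c,\phi_v^n(c))$ grows exponentially. The splitting of $G_v$ along $c$ extends to a splitting of $G$. In the resulting tree the translation length of $g\in G_v$ is $i(c,g)$, and it is at most a constant times the word length of $g$ in $G$. This contradicts polynomial growth. Mapping tori of multi-twists are cheap \cite[Lemma~4.1]{AGHK}, so Theorem~\ref{thm:cheap}(4) applies to $X$.
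\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
It suffices to show that $\Gamma$ is cheap. The first case is Theorem~\ref{thm:graph}.

In the second case, call a group \emph{NRH} if it is not hyperbolic relative to proper subgroups. A virtually polycyclic group is virtually cyclic or NRH. A right-angled Artin or Coxeter group is NRH, or is hyperbolic relative to a possibly empty family of NRH special subgroups \cite{BDM,BHS}. Refining the peripheral structure \cite[Corollary~1.14]{DS}, we may therefore assume that all the peripheral subgroups $P_i$ are NRH. Then $\phi$ permutes their conjugacy classes \cite[Lemma~3.2]{MO}.

The $P_i$ are undistorted \cite{DS}, so $N_\Gamma(P_i)$ is a polynomially growing mapping torus of $P_i$. It is cheap by Theorem~\ref{thm:graph} or Theorem~\ref{thm:cheap}(3). Each $P_i$ has finitely many conjugacy classes of torsion elements, and hence so does $G$ \cite[Theorem~4.2]{Osin}. Being residually finite, $G$ is virtually torsion-free. Now apply Theorem~\ref{thm:comb}.
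\end{proof}

\section{Groups with polynomial fillings}\label{sec:fill}

Let $X$ be a $K(G,1)$ with one vertex and finite skeleta. Let $C$ be the integral cellular chain complex of its universal cover, with the $\ell^1$-norm. We say that $G$ has \emph{polynomial fillings up to degree $j$} if there is $D$ such that, for $2\le i\le j$, every $(i-1)$-cycle $b$ bounds a chain of norm at most $D\|b\|^D$. This is independent of $X$, since equivariant chain maps and homotopies are bounded in each degree. It holds in all degrees for combable groups, which include $\mathrm{CAT}(0)$ and automatic groups; see \cite[Chapter~10]{Epstein}.

The next proof is a quantitative form of L\"uck's argument that mapping tori are $\ell^2$-acyclic \cite[Theorem~1.39]{Lueck02}. For free groups, Clay \cite{Clay} bounded the $\ell^2$-torsion in terms of the growth of the monodromy.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
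For $d\ge1$ we construct a chain map $f\colon C\to C$ with $f(gc)=\phi^d(g)f(c)$. Write $\|f_i\|$ for the largest norm of the image of an $i$-cell. Let $f$ fix the base vertex, and send the edge of a generator $s$ to a shortest path representing $\phi^d(s)$. Then $\|f_1\|\le e^{o(d)}$. For $i\ge2$, send a representative $\sigma$ of each orbit of $i$-cells to a filling of $f(\partial\sigma)$ of least norm. For $2\le i\le j$ this gives inductively
\[
\|f_i\|\le D\bigl(\|\partial_i\|\,\|f_{i-1}\|\bigr)^D\le e^{o(d)}.
\]

Let $\Lambda_d=\chi^{-1}(d\Z)=G\rtimes\langle u\rangle$, where $u$ acts as $\phi^d$. The complex $\Z\Lambda_d\otimes_{\Z G}C$ resolves $\Z[u^{\pm1}]$, and $f'(x\otimes c)=xu^{-1}\otimes f(c)$ lifts multiplication by $u^{-1}$. So the mapping cone $E$ of $1-f'$ is a based free resolution of $\Z$ over $\Z\Lambda_d$. Its rank $r_i$ in degree $i$ does not depend on $d$. Its basis elements in degrees at most $j+1$ have boundaries of norm at most $e^{o(d)}$.

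If $\chi(\Gamma_k)=d\Z$, then $\Gamma_k$ has index $[\Gamma:\Gamma_k]/d$ in $\Lambda_d$. Its homology is computed by $\Z\otimes_{\Z\Gamma_k}E$, which has rank $r_j[\Gamma:\Gamma_k]/d$ in degree $j$ and satisfies the same norm bounds. Hence the normalised Betti numbers in degree $j$ are at most $r_j/d$, and Lemma~\ref{lem:gabber} gives $\tau_j(\Gamma_k)\le r_j\,o(d)/d$. This proves (1).

For (2), take $X$ finite. The differentials of $E$ are matrices of bounded size and of operator norm at most $e^{o(d)}$. Their Fuglede--Kadison determinants therefore lie between $1$ and $e^{o(d)}$. Thus $d\,\rho^{(2)}(\Gamma)=\rho^{(2)}(\Lambda_d)=o(d)$.
\end{proof}

\section{A linearly growing mapping torus with prescribed torsion growth}

\subsection{The construction}

Let $Y$ be the mapping torus of the self-map $x\mapsto x^2y$, $y\mapsto xy$ of the rose with two petals. This map is a homotopy equivalence. It acts on first homology by $M=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, whose eigenvalues are $\lambda^{\pm1}$. The complex $Y$ has one vertex, three edges and two $2$-cells. Subdivide it to a flag simplicial complex.

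Let $L$ be the associated infinite cyclic cover, with deck group $\langle t\rangle$. It is a mapping telescope of homotopy equivalences, so it deformation retracts to a copy $R$ of the rose. Let $L_n=L/\langle t^n\rangle$, with vertex set $V_n$. All these complexes are flag. Let $o_i\in V_n$, for $i\in\Z/n$, be the lifts of the original vertex of $Y$, and let $T_n$ be the group of $2$-cycles of $L_n$ with coefficients in $\Q/\Z$.

\begin{lemma}\label{lem:cycles}
We have $H_2(L_n,\Z)=0$ and $|T_n|=\lambda^n+\lambda^{-n}-2$. If an element of $T_n$ vanishes on all triangles containing some $o_i$, then it is zero.
\end{lemma}

\begin{proof}
Every simplicial $2$-cycle is the subdivision of a cellular one. The coefficients of a cellular $2$-chain form a sequence of pairs $(c_i)_{i\in\Z/n}$, and the chain is a cycle exactly when $c_{i+1}=Mc_i$ for all $i$. So cycles correspond to fixed vectors of $M^n$. This gives the first two claims, as $|\det(M^n-I)|=\lambda^n+\lambda^{-n}-2\neq0$. Both $2$-cells at level $i$ have $o_i$ in their closure. So the last hypothesis forces $c_i=0$, and then all coefficients vanish.
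\end{proof}

Let $A_L$ be the right-angled Artin group on $L$, with generators $a_v$. Define
\[
\Gamma=A_L\rtimes\langle t\rangle,\qquad ta_vt^{-1}=a_{tv}.
\]
Let $\chi\colon\Gamma\to\Z$ send $t$ and every $a_v$ to $1$, and let $G=\ker\chi$. Fix a vertex $w$, put $a=a_w$, and let $\phi\in\Aut(G)$ be conjugation by $a$. Then $\Gamma=G\rtimes_\phi\Z$.

\begin{prop}\label{prop:group}
The group $\Gamma$ is residually finite, $G$ has type $\mathrm F$, the automorphism $\phi$ is linearly growing, and $\rho^{(2)}(\Gamma)=\log\lambda$.
\end{prop}

\begin{proof}
\emph{Residual finiteness.} Elements outside $A_L$ survive in $\langle t\rangle$. A non-trivial element of $A_L$ is supported on a finite full subcomplex. For large $n$ this subcomplex embeds in $L_n$ as a full subcomplex, so the element survives in the residually finite group $A_{L_n}\rtimes\Z/n$.

\emph{Type $\mathrm F$.} Let $\cD$ be the order complex of the poset of cosets $gA_\sigma$, where $g\in A_L$ and $\sigma$ is a simplex of $L$ or is empty. It is the directed union of the Deligne complexes of the finite full subcomplexes of $L$. These are contractible \cite{CD}, hence so is $\cD$. The group $\Gamma$ acts on $\cD$, with $A_L$ acting by left multiplication and $t$ by conjugation.

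Let $\cD_s$ be the full subcomplex on the cosets with $\sigma\neq\emptyset$. It has finitely many $\Gamma$-orbits of simplices. Their stabilisers are conjugates of the non-trivial free abelian groups $A_\sigma$, which $\chi$ maps onto $\Z$. So $G$ also acts cocompactly on $\cD_s$, with finitely generated free abelian stabilisers.

The remaining vertices form the $\Gamma$-set $\Gamma/\langle t\rangle$, on which $G$ acts freely and transitively. They are pairwise non-adjacent, and each has link the barycentric subdivision of $L$. Thus $\cD$ is obtained from $\cD_s$ by attaching one free $G$-orbit of cones on $L$. The cone on $L$ deformation retracts to the contractible subcomplex $L\cup\operatorname{Cone}(R)$. Hence $\cD_s\cup G\cdot\operatorname{Cone}(R)$ is a contractible cocompact $G$-complex with stabilisers of type $\mathrm F$. It follows that $G$ has type $\mathrm F$ \cite[Section~7.3]{Geo}.

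\emph{Linear growth.} Join any two vertices $u,v$ of $L$ by an edge path $u=v_0,\dots,v_r=v$. Then
\[a_u^na_v^{-n}=\prod_{i=0}^{r-1}\bigl(a_{v_i}a_{v_{i+1}}^{-1}\bigr)^n\]
has length $O(n)$ in $G$. For $\gamma\in\Gamma$ put $c_n(\gamma)=a^n\gamma a^{-n}\gamma^{-1}\in G$. We have $c_n(\gamma\delta)=c_n(\gamma)\,\gamma c_n(\delta)\gamma^{-1}$, and conjugation by a fixed $\gamma$ is bi-Lipschitz on $G$. So the elements $\gamma$ for which $c_n(\gamma)$ has length $O(n)$ form a subgroup. It is all of $\Gamma$, because
\[
c_n(t)=a^na_{tw}^{-n}\quad\text{and}\quad c_n(a_v)=(a^na_v^{-n})\cdot a_v(a_v^na^{-n})a_v^{-1}.
\]
Hence $\phi^n(g)=c_n(g)g$ has length $O(n)$ for every $g\in G$.

\emph{The $\ell^2$-torsion.} The contractible free $\Gamma$-complex $E\Gamma\times\cD$ is, up to equivariant homotopy, the homotopy pushout of
\[
E\Gamma\times\cD_s\longleftarrow\Gamma\times_{\langle t\rangle}L\longrightarrow\Gamma\times_{\langle t\rangle}\R .
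\]
Up to homotopy, the left term is built from finitely many pieces $(\Gamma\times_{A_\sigma}\R^{|\sigma|})\times D^i$ with $\sigma\ne\emptyset$. So both outer terms are $\ell^2$-acyclic with zero $\ell^2$-torsion. Over $\Z[t^{\pm1}]$, the cellular chain complex of $L$ is the direct sum of $t-1$ in degrees $1,0$ and $tI-M$ in degrees $2,1$. It is $\ell^2$-acyclic, and the two determinants are the Mahler measures $1$ and $\lambda$. The middle term therefore has $\ell^2$-torsion $-\log\lambda$, and additivity gives $\rho^{(2)}(\Gamma)=\log\lambda$.
\end{proof}

\subsection{The torsion of a finite cover}

Let $\theta$ be a homomorphism from $A_L$ onto a finite group $F$, and write $f_v=\theta(a_v)$. We say that $\theta$ has \emph{level $(n,m)$}, where $m\ge2$, if
\begin{itemize}
\item $f_{t^nv}=f_v$ and $f_v^m=1$ for every $v$; and
\item there is a homomorphism $\kappa\colon F\to(\Z/m)^{V_1}$ sending each $f_v$ to the basis vector indexed by the image of $v$ in $V_1$.
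\end{itemize}
We write $\kappa_v$ for the corresponding coordinate of $\kappa$. The subgroup
\[\Delta=\ker\theta\rtimes\langle t^n\rangle\]
has index $n|F|$ in $\Gamma$. If $\ker\theta$ is $t$-invariant, then $\Delta$ is the kernel of $\Gamma\to F\rtimes\Z/n$, and so is normal.

For $J\subseteq V_n$, let $Z_n(\theta,J)$ be the group of functions $z\colon F\to T_n$ such that, for all $v\in J$ and $g\in F$,
\begin{equation}\label{eq:cond}
\sum_{h\in g\langle f_v\rangle}z(h)\quad\text{vanishes on every triangle containing }v.
\end{equation}

\begin{prop}\label{prop:formula}
There is a constant $c$, depending only on $Y$, such that whenever $\theta$ has level $(n,m)$,
\[
0\le\tau_2(\Delta)-\frac{\log|Z_n(\theta,V_n)|}{n|F|}\le\frac cm .
\]
Moreover $H_i(\Delta,\Z)$ is torsion-free for $i\ge3$.
\end{prop}

\begin{proof}
\textbf{Step 1:} \emph{Reduction to a finite complex.}
Order the vertices of each simplex using a total order on $V_1$. Consider the cover of the Salvetti complex of $L$ with fundamental group $\ker\theta$. Its cellular chain complex is $\widetilde W=\bigoplus_\sigma\Z F\,e_\sigma$, where $\sigma$ runs over the simplices of $L$ and the empty set, $e_\sigma$ has degree $|\sigma|$, and
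\[
\partial(xe_\sigma)=\sum_i(-1)^ix(f_{v_i}-1)e_{\sigma\setminus v_i}\qquad\text{for }\sigma=\{v_0<v_1<\cdots\}.
\]
The map $\beta(xe_\sigma)=xe_{t^n\sigma}$ is induced by a cellular automorphism of this cover, whose mapping torus is a $K(\Delta,1)$. So the mapping cone of $1-\beta$ computes $H_*(\Delta,\Z)$.

The kernel of $1-\beta$ is $\Z F$ in degree $0$. Its cokernel $W$ is given by the same formula as $\widetilde W$, with $L_n$ in place of $L$. Thus the cone surjects onto $W$, and the homology of the kernel of this surjection is $\Z F$, in degree $1$. For $i\ge2$ the map $H_i(\Delta,\Z)\to H_i(W)$ is therefore injective with torsion-free cokernel, and is an isomorphism on torsion subgroups. Since $W$ vanishes above degree $3$, the last assertion follows.

\smallskip\noindent\textbf{Step 2:} \emph{A splitting of $W$.}
The following is a chain-level relative of the splitting of polyhedral products in \cite{BBCG}. The vertices of a simplex $\sigma$ have distinct images in $V_1$. Hence $F_\sigma=\langle f_v:v\in\sigma\rangle$ is isomorphic to $(\Z/m)^\sigma$, and for each coset $gF_\sigma$ the coordinates $\kappa_v$ give an identification
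\begin{equation}\label{eq:tensor}
\Z[gF_\sigma]=\bigotimes_{v\in\sigma}\Z[\Z/m].
\end{equation}
Here right multiplication by $f_v$ shifts the factor indexed by $v$. For $\rho\subseteq\sigma$ let
\[
\cB(\sigma,\rho)=\Bigl\{\sum_{h\in gF_\rho}h\ :\ g\in F,\ \kappa_v(g)\ne0\text{ for all }v\in\sigma\setminus\rho\Bigr\}.
\]
The union of these sets over $\rho\subseteq\sigma$ is a basis of $\Z F$. Indeed, in \eqref{eq:tensor} it is the tensor power of the basis $[1],\dots,[m-1],\sum_i[i]$.

Let $x\in\cB(\sigma,\rho)$. If $v\in\rho$, then $x(f_v-1)=0$. If $v\in\sigma\setminus\rho$, then both $x$ and $xf_v$ lie in $\cB(\sigma\setminus v,\rho)$. So $W=P\oplus N$ as chain complexes, where $P$ is spanned by the basis elements $xe_\sigma$ with $\rho=\emptyset$, and $N$ by the others.

If $Y$ has $q$ triangles, then
\[\rk N_3=nq|F|\bigl(1-(1-1/m)^3\bigr)\le3nq|F|/m.\]
In our basis, the boundary of a basis element of $N_3$ has norm at most $4$. By Lemma~\ref{lem:gabber}, $\log|H_2(N)_\tors|\le cn|F|/m$ with $c=3q\log4$.

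\smallskip\noindent\textbf{Step 3:} \emph{The torsion of $P$.}
It remains to show that $H_2(P)_\tors\cong Z_n(\theta,V_n)$. For $i=2,3$ define
\[
\Psi\colon P_i\to\Z F\otimes C_{i-1}(L_n),\qquad \Psi(xe_\sigma)=x\prod_{v\in\sigma}(f_v-1)\otimes\sigma,
\]
where $C_*(L_n)$ is the simplicial chain complex. This commutes with the boundary maps.

In $\Z[\Z/m]$, the map $[i]\mapsto[i+1]-[i]$ takes the span of $[1],\dots,[m-1]$ isomorphically onto the augmentation ideal $I$, and $\Z[\Z/m]=I\oplus\Z[0]$. By \eqref{eq:tensor}, $\Psi$ is split injective in each degree. For the same reason, $\Psi(P_3)\otimes\Q/\Z$ consists of those $2$-chains whose coefficient at each triangle $\sigma$, viewed as a function $F\to\Q/\Z$, sums to zero over every coset $g\langle f_v\rangle$ with $v\in\sigma$.

Since $H_2(L_n,\Z)=0$, the map $\partial\colon P_3\to P_2$ is injective. Therefore
\[
H_2(P)_\tors=(P_2/\partial P_3)_\tors\cong\ker\bigl(P_3\otimes\Q/\Z\to P_2\otimes\Q/\Z\bigr).
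\]
The map $\Psi$ identifies this kernel with the group of cycles in $\Psi(P_3)\otimes\Q/\Z$. A $2$-cycle with coefficients in $\Z F\otimes\Q/\Z$ is a function $F\to T_n$, and it lies in $\Psi(P_3)\otimes\Q/\Z$ exactly when \eqref{eq:cond} holds for all $v\in V_n$ and $g\in F$.
\end{proof}

\subsection{Prescribing the torsion}

When $m$ is much larger than $n$, the conditions \eqref{eq:cond} are too few to matter. When $n$ is much larger than $m$, they can kill almost everything. We interpolate between these regimes by imposing the conditions on a random set of vertices.

\begin{prop}\label{prop:dense}
Let $\Gamma'$ be a finite index normal subgroup of $\Gamma$. As $\Delta$ ranges over the finite index normal subgroups of $\Gamma$ contained in $\Gamma'$, the closure of the set of values $\tau_2(\Delta)$ contains $[0,\log\lambda]$.
\end{prop}

\begin{proof}
Fix $s\in[0,1]$ and $\varepsilon>0$. Choose $m_0\ge2$ and then $n_0$, both multiples of the exponent of $\Gamma/\Gamma'$, such that
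\[c/m_0<\varepsilon\quad\text{and}\quad(1-1/m_0)^{n_0}<\varepsilon.\]
Let $\theta_0\colon A_L\to F_0$ be the natural map to $\Gamma/\Gamma'\times(\Z/m_0)^{V_{n_0}}$, with $F_0$ its image. Its kernel is $t$-invariant, and it has level $(n,m_0)$ for every multiple $n$ of $n_0$. From now on $F_0$ is fixed and $n$ is a large multiple of $n_0$. For $J\subseteq V_n$ put
\[
\gamma(J)=\frac{\log|Z_n(\theta_0,J)|}{|F_0|\log|T_n|}\in[0,1].
\]
Clearly $\gamma(\emptyset)=1$. Call $J$ \emph{full} if every residue class modulo $n_0$ contains some $i$ with $o_i\in J$.

\smallskip\noindent\textbf{Step 1:} \emph{If $J$ is full, then $\gamma(J)<\varepsilon$.}
Let $z\in Z_n(\theta_0,J)$. The element $f_i=\theta_0(a_{o_i})$ depends only on $i$ modulo $n_0$. By Lemma~\ref{lem:cycles}, $z$ sums to zero over every coset $g\langle f_i\rangle$, for every $i\in\Z/n_0$. The coordinates indexed by the vertices $o_i\in V_{n_0}$ give a surjection $F_0\to(\Z/m_0)^{n_0}$ which sends the $f_i$ to the standard basis. If the $i$th coordinate of $g$ is zero, then
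\[z(g)=-\sum_{l=1}^{m_0-1}z(gf_i^l),\]
and each $gf_i^l$ has fewer zero coordinates than $g$. By induction, $z$ is determined by its values on the $(1-1/m_0)^{n_0}|F_0|$ elements with no zero coordinate. This proves the claim.

\smallskip\noindent\textbf{Step 2:} \emph{Averaging over $J$.}
Let $p>1$ be an integer with $p\equiv1\pmod{|F_0|}$. Combine $\theta_0$ with the natural map to $(\Z/p)^{V_n}$ to obtain
\[\theta\colon A_L\to F=F_0\times(\Z/p)^{V_n}.\]
This is onto because the factors have coprime orders. As $m_0$ divides $|F_0|$, it is coprime to $p$, and $\theta$ has level $(n,m_0p)$. The associated subgroup $\Delta$ is normal in $\Gamma$ and lies in $\Gamma'$.

Identify the group of functions $F\to T_n$ with $T_n^{F_0}\otimes\bigotimes_{v\in V_n}\Z[\Z/p]$. By coprimality, $\langle\theta(a_v)\rangle$ is the product of $\langle\theta_0(a_v)\rangle$ and the copy of $\Z/p$ indexed by $v$. So $z$ satisfies \eqref{eq:cond} at $v$ exactly when the augmentation of the factor indexed by $v$ sends $z$ into
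\[Z_n(\theta_0,\{v\})\otimes\bigotimes_{u\ne v}\Z[\Z/p].\]

Give $\Z[\Z/p]$ the basis $[0],[1]-[0],\dots,[p-1]-[0]$. Write $z=\sum_bz_b\otimes b$ in the resulting tensor basis, and let $J(b)$ be the set of vertices at which $b$ has the factor $[0]$. The augmentation at $v$ kills $b$ if $v\notin J(b)$, and sends the remaining $b$ to distinct basis elements. Hence $z\in Z_n(\theta,V_n)$ if and only if $z_b\in Z_n(\theta_0,J(b))$ for every $b$.

There are $(p-1)^{|V_n|-|J|}$ basis elements with $J(b)=J$, and $|F|=|F_0|p^{|V_n|}$. Therefore
\[
\frac{\log|Z_n(\theta,V_n)|}{|F|\log|T_n|}=\sum_{J\subseteq V_n}\Bigl(\frac1p\Bigr)^{|J|}\Bigl(1-\frac1p\Bigr)^{|V_n|-|J|}\gamma(J)=:E(p).
\]
This is the expectation of $\gamma(J)$ when each vertex is put in $J$ independently with probability $1/p$. By Proposition~\ref{prop:formula},
\begin{equation}\label{eq:approx}
\Bigl|\tau_2(\Delta)-E(p)\frac{\log|T_n|}{n}\Bigr|<\varepsilon .
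\end{equation}

\smallskip\noindent\textbf{Step 3:} \emph{Choosing $n$ and $p$.}
Let $p_0<p_1<\cdots$ be the integers that are at least $n^{2/3}$ and congruent to $1$ modulo $|F_0|$. For $p=p_0$, the probability that $J$ is not full is at most $n_0(1-1/p_0)^{n/n_0}$. This tends to $0$ as $n\to\infty$, because $p_0\le n^{2/3}+|F_0|$. Coupling the random sets for $p_l$ and $p_{l+1}$ vertex by vertex gives
\[
|E(p_l)-E(p_{l+1})|\le|V_n|\Bigl(\frac1{p_l}-\frac1{p_{l+1}}\Bigr)\le|V_1|\,|F_0|\,n^{-1/3}.
\]
Using Step~1 and Lemma~\ref{lem:cycles}, fix $n$ so large that $E(p_0)<2\varepsilon$, that all these differences are less than $\varepsilon$, and that $|n^{-1}\log|T_n|-\log\lambda|<\varepsilon$.

For this $n$ we have $E(p_l)\to\gamma(\emptyset)=1$ as $l\to\infty$. So $|E(p_l)-s|<2\varepsilon$ for some $l$. By \eqref{eq:approx}, the corresponding subgroup satisfies
\[|\tau_2(\Delta)-s\log\lambda|<(2+2\log\lambda)\varepsilon.\qedhere\]
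\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
For $j=2$ take the groups of Proposition~\ref{prop:group}. Only (2) remains to be proved. Enumerate the finite index normal subgroups of the finitely generated group $\Gamma$ as $K_1,K_2,\dots$, and put $\Gamma_0=\Gamma$. By Proposition~\ref{prop:dense} we can choose finite index normal subgroups $\Gamma_k\le\Gamma_{k-1}\cap K_k$ with $|\tau_2(\Gamma_k)-s_k|<1/k$. We take them of the form constructed in its proof, so that Proposition~\ref{prop:formula} applies to them.

The chain is cofinal, and has trivial intersection because $\Gamma$ is residually finite. There is no torsion in degree $0$, and none in degrees $i\ge3$ by Proposition~\ref{prop:formula}. Finally $\tau_1(\Gamma_k)\to0$ by Theorem~\ref{thm:B}(1), whose filling hypothesis is empty in degree $1$.

For $j>2$, let $F_2$ be the free group of rank two, and use the automorphism $\phi\times\mathrm{id}$ of $G\times F_2^{\,j-2}$. Its mapping torus is $\Gamma\times F_2^{\,j-2}$, which has $\ell^2$-torsion $(-1)^j\log\lambda$. If $(\Lambda_k)$ is a cofinal residual chain in $F_2$, then $(\Gamma_k\times\Lambda_k^{j-2})$ is one in the mapping torus. The homology of $\Lambda_k^{j-2}$ is free abelian, and its normalised Betti numbers tend to $1$ in degree $j-2$ and to $0$ in all other degrees. The K\"unneth formula now gives (2).
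\end{proof}

\begin{thebibliography}{ABFG25}

\bibitem[ABFG25]{ABFG} M.~Abert, N.~Bergeron, M.~Fr\k{a}czyk and D.~Gaboriau, \emph{On homology torsion growth}, J. Eur. Math. Soc. (2025); arXiv:2106.13051.

\bibitem[AGHK23]{AGHK} N.~Andrew, Y.~Guerch, S.~Hughes and M.~Kudlinska, \emph{Homology growth of polynomially growing mapping tori}, arXiv:2305.10410.

\bibitem[AHK22]{AHK} N.~Andrew, S.~Hughes and M.~Kudlinska, \emph{Torsion homology growth of polynomially growing free-by-cyclic groups}, arXiv:2211.04389.

\bibitem[AOS21]{AOS21} G.~Avramidi, B.~Okun and K.~Schreve, \emph{Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. 226 (2021).

\bibitem[AOS24]{AOS24} G.~Avramidi, B.~Okun and K.~Schreve, \emph{Edge subdivisions, the $L^2$-homology of right-angled Coxeter groups, and the Singer Conjecture}, preprint (2024).

\bibitem[BBCG10]{BBCG} A.~Bahri, M.~Bendersky, F.~R.~Cohen and S.~Gitler, \emph{The polyhedral product functor: a method of decomposition for moment-angle complexes, arrangements and related spaces}, Adv. Math. 225 (2010).

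\bibitem[BDM09]{BDM} J.~Behrstock, C.~Dru\c{t}u and L.~Mosher, \emph{Thick metric spaces, relative hyperbolicity, and quasi-isometric rigidity}, Math. Ann. 344 (2009).

\bibitem[BHS17]{BHS} J.~Behrstock, M.~F.~Hagen and A.~Sisto, \emph{Thickness, relative hyperbolicity, and randomness in Coxeter groups}, with an appendix written jointly with P.-E.~Caprace, Algebr. Geom. Topol. 17 (2017).

\bibitem[BB97]{BB} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

\bibitem[CD95]{CD} R.~Charney and M.~W.~Davis, \emph{The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups}, J. Amer. Math. Soc. 8 (1995).

\bibitem[Cla17]{Clay} M.~Clay, \emph{$\ell^2$-torsion of free-by-cyclic groups}, Q. J. Math. 68 (2017).

\bibitem[CG12]{CG} L.~J.~Corredor and M.~A.~Gutierrez, \emph{A generating set for the automorphism group of a graph product of abelian groups}, Internat. J. Algebra Comput. 22 (2012).

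\bibitem[DL03]{DL} M.~W.~Davis and I.~J.~Leary, \emph{The $\ell^2$-cohomology of Artin groups}, J. London Math. Soc. 68 (2003).

\bibitem[DS05]{DS} C.~Dru\c{t}u and M.~Sapir, \emph{Tree-graded spaces and asymptotic cones of groups}, Topology 44 (2005).

\bibitem[E+92]{Epstein} D.~B.~A.~Epstein, J.~W.~Cannon, D.~F.~Holt, S.~V.~F.~Levy, M.~S.~Paterson and W.~P.~Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem[Fio24]{Fio} E.~Fioravanti, \emph{Coarse-median preserving automorphisms}, Geom. Topol. 28 (2024).

\bibitem[Geo08]{Geo} R.~Geoghegan, \emph{Topological methods in group theory}, Springer, 2008.

\bibitem[GL15]{GL15} V.~Guirardel and G.~Levitt, \emph{Splittings and automorphisms of relatively hyperbolic groups}, Groups Geom. Dyn. 9 (2015).

\bibitem[GL17]{GL17} V.~Guirardel and G.~Levitt, \emph{JSJ decompositions of groups}, Ast\'erisque 395 (2017).

\bibitem[Guo26]{Guo} Q.~Guo, \emph{Cofinal towers of hyperbolic link complements with vanishing homology torsion}, arXiv:2608.06601.

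\bibitem[HL25]{HL} S.~Hughes and W.~L\"uck, \emph{$L^2$-torsion of automorphisms}, arXiv:2510.20959.

\bibitem[Kam26]{Kam} H.~Kammeyer, \emph{A counterexample to the determinant approximation conjecture}, arXiv:2609.15567.

\bibitem[KM16]{KM} P.~H.~Kropholler and A.~Martino, \emph{Graph-wreath products and finiteness conditions}, J. Pure Appl. Algebra 220 (2016).

\bibitem[L\"uc94]{Lueck94} W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

\bibitem[L\"uc02]{Lueck02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[L\"uc13]{Lueck13} W.~L\"uck, \emph{Approximating $L^2$-invariants and homology growth}, Geom. Funct. Anal. 23 (2013).

\bibitem[MPP19]{MP} E.~Mart\'inez-Pedroza and P.~Przytycki, \emph{Dismantlable classifying space for the family of parabolic subgroups of a relatively hyperbolic group}, J. Inst. Math. Jussieu 18 (2019).

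\bibitem[MO12]{MO} A.~Minasyan and D.~Osin, \emph{Fixed subgroups of automorphisms of relatively hyperbolic groups}, Q. J. Math. 63 (2012).

\bibitem[OS21]{OS} B.~Okun and K.~Schreve, \emph{Torsion invariants of complexes of groups}, arXiv:2108.08892.

\bibitem[Osi06]{Osin} D.~Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).

\end{thebibliography}

\end{document}
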